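\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
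\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The Rank Conjecture for Free Actions on Products of Odd Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We prove that if $(\Z/p)^r$ acts freely on a finite dimensional complex with the homotopy type of a product of $k$ odd dimensional spheres, then $r\le k$. There is no restriction on the size of $p$, on the dimensions of the spheres, or on the action on homology. Together with VandeBogert's theorem at the prime $2$, this shows that a finite group acting freely on a product of $k$ odd spheres has rank at most $k$.

The proof degenerates the action along a valuation to an extension of group schemes. We use the Hopf ring for Brown--Peterson cohomology to show that the splitting of this extension is controlled by at most $k$ parameters.
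\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

By a classical theorem of P.~A.~Smith \cite{Sm}, the group $\Z/p\times\Z/p$ cannot act freely on a sphere. Products of rotations give a free action of $(\Z/p)^k$ on any product of $k$ odd dimensional spheres, and the \emph{rank conjecture} asserts that no elementary abelian group of larger rank acts freely on a product of $k$ spheres. Constructions of free actions are measured against this conjecture. For instance, Adem, Davis and \"Unl\"u \cite{ADU} use representations of small fixity to make many groups of rank $r$ act freely on $r$ odd spheres, and the conjecture predicts that fewer spheres never suffice.

The conjecture is known for two spheres \cite{Co,He}. For odd $p$ and spheres of equal dimension it follows from work of Carlsson \cite{Ca}, Browder \cite{Br} and Adem--Browder \cite{AB}; see also \cite{ABe,Ya}. For unequal dimensions, Hanke \cite{Ha} proved it when $p$ exceeds three times the dimension of the product, and Okutan--Yal\c{c}\i n \cite{OY} when the dimensions are large compared with their differences. Recently VandeBogert \cite{VB} settled the prime $2$, by proving that a finite free $(\Z/2)^r$--complex has total Betti number at least $2^r$. His argument applies to chain complexes, and for chain complexes that bound fails at odd primes \cite{IW}. The odd primary estimate announced in \cite{VB} gives $r\le k(p-1)/\log_2p$.

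Our main result proves the conjecture for odd spheres at all odd primes.

\begin{theorem}\label{main}
Let $p$ be an odd prime. If $(\Z/p)^r$ acts freely and cellularly on a finite dimensional CW--complex $X\simeq \mathbb S^{n_1}\times\dots\times\mathbb S^{n_k}$ with all $n_i$ odd, then $r\le k$.
\end{theorem}

\noindent Recall that the \emph{rank} of a finite group is the largest $r$ for which it contains some $(\Z/p)^r$. Combining the theorem with \cite[Corollary D]{VB} gives

\begin{corollary}\label{groups}
A finite group which acts freely on a product of $k$ odd dimensional spheres has rank at most $k$.
\end{corollary}

\noindent In particular the actions of rank $r$ groups on $r$ spheres in \cite{ADU} use the least possible number of odd spheres. We do not treat products with even dimensional factors, and for these the conjecture remains open at odd primes.

In the simply connected case we obtain a sharper statement, of the kind proved for equal dimensions in \cite{AB}.

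\begin{theorem}\label{sharp}
Let $G=(\Z/p)^r$ act as in Theorem~\ref{main}, and assume that all $n_i\ge3$. Let $E\subset G$ be the kernel of the action on $H_*(X;\Z)$, and let $U$ be the space of primitive elements in $H_*(X;\F_p)$. Then
$$\rk E\le\dim U^G\qquad\text{and}\qquad r\le k-(p-3)\rk(G/E).$$
\end{theorem}

\noindent Thus for $p\ge5$ a free action of rank $k$ on such a product is homologically trivial.

We now describe the method. If the generators of $H^*(X)$ transgressed to polynomials $f_1,\dots,f_k$ whose common zeros were accounted for by isotropy, the theorem would follow from Krull's height theorem, as in \cite{Ca}. For unequal dimensions, higher differentials and Steenrod operations stand in the way. We recover the $f_i$ one valuation at a time. A valuation degenerates the group to a finite group scheme, and we push this degeneration as far as the cochains of the orbit space allow (\S2). What remains is an extension of group schemes (\S3). It splits once a matrix $\ell$ and a vector $f\in\ker\ell$ vanish. The matrix has $k^2$ entries, but it lifts to a solution of an equation in the Hopf ring for $BP$, and this forces its entries to depend on at most $\rk\ell$ parameters (\S\S4--5). So $\ell$ and $f$ together depend on at most $k$ parameters, whereas at a suitable valuation they must depend on $r$ (\S6).

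Several of these steps have classical models. Testing an action on infinitesimal subgroups comes from the theory of support varieties \cite{Cs,SFB}, and the repeated rescaling is in the spirit of Langton's argument \cite{La}. Proposition~\ref{equation}(a) is an analogue of Minkowski's lemma, and rests on the computations of Ravenel and Wilson \cite{RW}. The passage to square--zero operators in Lemma~\ref{summand} is related to Thompson's replacement theorem \cite{Th}.

\section{Filtered Cochains and Models}

In this section we attach a filtration of the cochains of the group to a valuation, and ask when it extends to the cochains of the orbit space.

Until the end of the proof of Theorem~\ref{sharp}, $X\simeq\prod_{i=1}^k\mathbb S^{2m_i+1}$ with $m_i\ge1$. We write $G=E\times E'$, where $E$ is the kernel of the action on $H_*(X;\Z)$, and we now let $r\geq1$ denote the rank of $E$. Put $M=X/E$ and fix $N\ge2$ with $2N>\dim M$.

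The Pontryagin ring $P=H_*(\Omega X;\F_p)$ is polynomial on primitive spherical classes $u_i$ of degree $2m_i$. We give $u_i$ \emph{weight} $m_i$. The span of the $u_i$ is the reduction of the lattice of integral primitives, and suspension identifies it with the $E'$--module $U$. Let $\Lambda$ be the cobar construction on the graded dual $P^*$. It is equivalent to the exterior algebra $H^*(X)$ on classes $\xi_i$ of degree $2m_i+1$ and weight $m_i$. We keep these letters after extending scalars.

Complexes are graded cohomologically and lie in derived $\infty$--categories \cite{Lu}. For complexes, \emph{algebra} means $\mathbb E_1$--algebra and \emph{commutative} means $\mathbb E_\infty$.

\begin{definition}
A \emph{test datum} $(\cO,x,\pi)$ consists of a valuation ring $\cO$, of any rank, in an algebraically closed field $\mathbb K$ of characteristic $p$, and nonzero elements $x\in E\otimes\cO$ and $\pi\in\cO$. Its \emph{level} is $\rho=|\pi|^{-1}$. We write $|x|$ for the largest absolute value of a coordinate of $x$, and put $\sigma=\max(1,\rho|x|)$.
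\end{definition}

For $j\ge1$ let $a_j=(x/\pi)^{1/p^j}$, with roots taken coordinatewise. The $\cO$--lattice spanned by $E$ and $a_1,\dots,a_r$ contains every $a_j$. To see this, choose coordinates on $E$ so that the last $r-h$ coordinates of $x/\pi$ lie in $\cO$, while no nontrivial $\F_p$--combination $\lambda$ of the first $h$ does. These $h$ coordinates are roots of the additive polynomial $T\prod_\lambda(1-T/\lambda)\in\cO[T]$. For $j>h$, taking $p^j$--th roots expresses $a_j$ in terms of $E$ and $a_{j-1},\dots,a_{j-h}$.

Let $L$ be the dual lattice of additive functions $\phi:E\to\mathbb K$. Since $\phi^p(a_j)=\phi(a_{j+1})^p$, it is closed under $p$--th powers, so it generates a Hopf order $H\subset\cO^E$. A function $\mu$ on $E^n$ now has two norms: the supremum norm $|\mu|$, and the norm $\|\mu\|$ with unit ball $H^{\otimes n}$. By elementary divisors, the additive functions have a basis $y_1,\dots,y_r$ which is orthonormal for the first norm and orthogonal for the second, with
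\begin{equation}\label{norms}
\|y_1\|=\sigma^{1/p},\qquad \|y_i\|\le\sigma^{1/p^2}\quad(i>1).
\end{equation}
The monomials with exponents less than $p$ give a basis of $C^*(E;\cO)$ with the same orthogonality properties. The differential preserves their multidegree in $y_1,\dots,y_r$. Hence $H^*(E;\cO)$ has an orthogonal basis of monomials in the $y_i$ and their Bocksteins $s_i$, where $\|s_i\|=\|y_i\|^p$. Moreover a subcomplex defined by bounds on the two norms has the cohomology defined by the same bounds.

Define a filtered cosimplicial ring, and hence a filtered commutative algebra, by
$$\cK_c=\{\mu\in C^*(E;\cO):\|\mu\|\le\rho^c\}\ \ (c\ge1),\qquad \cK_0=\cO,\qquad\cK_c=0\ \ (c<0).$$
A subscript $\infty$ denotes the underlying unfiltered object, so $\cK_\infty=C^*(E;\cO)$. Let $\cK^<\subset\cK$ be defined using strict inequalities for $c\ge1$. A class of degree $d$ has norm at most $\sigma^{d/2}$. Therefore, for $c\ge0$,
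\begin{equation}\label{vanish}
H^j(\cK_\infty/\cK_c)=0\ \text{ for } j\le2c,\ \text{ and for } j\le 2c+2 \text{ if } c\ge1 \text{ and } |x|^{c+1}\le|\pi|.
\end{equation}

\begin{lemma}\label{levels}
Fix $\cO$ and $x$ with $|x|<1$, and let $\rho>1$.
\begin{enumerate}
\item[(a)] $\cK^<(\rho)$ is the union of the $\cK(\rho'')$ with $\rho''>\rho$.
\item[(b)] If $o\in H^*(E;\cO)$ has $\|o\|>\rho^c$, where $c\geq 1$, then there is a level $1<\rho'<\rho$ at which $\|o\|=(\rho')^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
The norm of an additive function or of a cohomology class is computed by evaluation on the generators of the dual lattice. As a function of the level it is thus the maximum of finitely many monomials $A\rho^w$ with $w\ge0$ rational. For $\cO$--valued classes $A\le|x|^w$, because the two norms agree at the level $|x|^{-1}$. This gives (b). If $A\rho^w<\rho^c$, the inequality persists at slightly higher levels. If $A\rho^w\le\rho^c$, it becomes strict at all lower levels greater than $1$. Applying these remarks to products of the $\|y_i\|$ gives (a).
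\end{proof}

We regard filtered complexes as graded modules over $\cO[\tau]$, and call the grading \emph{weight}. The \emph{fibre} of a $\cK$--module is its base change along $\cK\to\cK_0=\cO$.

\begin{definition}
A $\cK$--algebra $\cA$ is \emph{pure} if it is built by attaching, for $w=1,2,\dots$ in turn, finitely many free generators (cells) of weight $w$ and degree $2w+1$. An $\cA$--module is \emph{pure} if it is built, in order of increasing weight, from finitely many cells of weight $w\in\Z$ and degree $2w$.
\end{definition}

By Nakayama's lemma, a cell structure on the fibre of an object with weights bounded below lifts to the object. Over $\cO$, an algebra is pure exactly when its bar construction is, in each weight $w$, finite free and concentrated in degree $2w$. So tensor products of pure algebras are pure.

\begin{lemma}\label{words}
If $\cA$ is pure and $c\geq0$, then $H^j(\cK_\infty/\cK_c)\to H^j(\cA_\infty/\cA_c)$ is bijective for $j\le2c+1$ and injective for $j=2c+2$.
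\end{lemma}

\begin{proof}
As a $\cK$--module, $\cA$ is built from the words in its cells. A nonempty word of weight $w$ has degree at least $2w+1$. It contributes a shifted copy of $\cK_\infty/\cK_{c-w}$, which by \eqref{vanish} has cohomology only in degrees $\ge2c+2$.
\end{proof}

Consequently, for pure algebras $\cA$ and $\cB$, the space of filtered lifts of a map $\cA_\infty\to\cB_\infty$ is empty or contractible. The obstruction to lifting over a cell of weight $w$ lies in $H^{2w+1}(\cK_\infty/\cK_w)$. For pure modules, every underlying map lifts uniquely.

\begin{definition}
A \emph{model} is a pure algebra $\cA$ with an equivalence of $\cK_\infty$--algebras $\cA_\infty\simeq C^*(M;\cO)$. A test datum is \emph{admissible} if it has a model.
\end{definition}

By base change, a model gives models at all lower levels. Restricting a model to the trivial subgroup gives a filtration of $C^*(X;\cO)$. Its bar construction is $C^*(\Omega X;\cO)$ with the Postnikov filtration, so the fibre of a model is canonically $\Lambda$.

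The unfiltered algebra $C^*(M)$ does have cells of the required degrees. The formal algebra $C^*(X;\Z)$ has one cell of degree $2w+1$ for each monomial of weight $w\ge1$ in $P$. Suppose that the cells of weight less than $w$ have been attached equivariantly, with trivial action. The cofibre of the resulting map to $C^*(X;\Z)$ has its lowest cohomology in degree $2w+1$. This is a lattice on which $E$ acts unipotently, hence trivially, so the next cells can be attached equivariantly as well. Taking homotopy fixed points, we obtain finite cell algebras $A^{(w)}\to C^*(M;\cO)$ whose cofibres have cohomology in degrees $\ge2w+3$. This property determines the skeleta $A^{(w)}$ up to equivalence.

\begin{proposition}\label{finite}
Let $w_0=N+\max m_i$.
\begin{enumerate}
\item[(a)] An admissible datum satisfies $|x|^N\le|\pi|$.
\item[(b)] A datum with $|x|^2\le|\pi|$ is admissible.
\item[(c)] A datum is admissible if and only if $A^{(w_0)}$ underlies a pure algebra.
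\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $A^{(w_0)}$ underlies a pure algebra, as it does for an admissible datum. Since $H^{2N}(A^{(w_0)})=H^{2N}(M;\cO)=0$, Lemma~\ref{words} shows that $s_1^N$ vanishes in $\cK_\infty/\cK_{N-1}$. Thus $\sigma^N\le\rho^{N-1}$, which gives $|x|^N\le|\pi|$.

Now suppose that $A^{(w-1)}$ underlies a pure algebra $\cA$. The obstruction to filtering the next cells lies in $H^{2w+2}(\cA_\infty/\cA_w)$. The fibre of $\cA$ agrees with $\Lambda$ in weights less than $w$, and consists of words of length at least two in the other weights. Counting degrees as in Lemma~\ref{words}, we see that only $1$ and the $\xi_i$ with $m_i<w$ contribute. They contribute $H^{2w+2}(\cK_\infty/\cK_w)$ and the groups $H^{2(w-m_i)+1}(\cK_\infty/\cK_{w-m_i})$. By \eqref{vanish} these vanish for all $w$ if $|x|^2\le|\pi|$, and for $w>w_0$ if $|x|^N\le|\pi|$.
\end{proof}

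Let $\mathcal S$ be the set of valuation rings of the rational function field $\F_p(x,\pi)=\F_p(x_1,\dots,x_r,\pi)$ which contain $x$ and $\pi$ and extend to an admissible datum.

\begin{proposition}\label{compact}
\begin{enumerate}
\item[(a)] Admissibility is unaffected by extension of the valued field.
\item[(b)] There are finitely many finitely generated normal rings $B_i$, with $\F_p[x,\pi]\subset B_i\subset\F_p(x,\pi)$, such that $\mathcal S$ consists of the valuation rings containing some $B_i$.
\item[(c)] If $\cO$ and $x$ are fixed and the coordinates of $x$ are algebraically independent, there is a largest admissible level.
\end{enumerate}
\end{proposition}

\begin{proof}
The data in Proposition~\ref{finite}(c) consist of finitely many cells and an equivalence of finite cell algebras. They are therefore defined over a finitely generated filtered cosimplicial subring of $\cK$. That a cochain $\mu$ lies in $\cK_c$ is witnessed by finitely many elements of $\cO$: the values of $\mu$, the coefficients expressing $\pi^c\mu$ as a polynomial in elements $\phi\in L$, and the values of these $\phi$ on $E$ and on $a_1,\dots,a_r$. So there is a finitely generated subring $B\subset\cO$ such that every homomorphism from $B$ to the ring of a test datum, preserving $x$ and $\pi$, makes that datum admissible.

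Statement (a) now follows from the model completeness of algebraically closed valued fields \cite{Ro}; trivially valued data are always admissible. It also follows that $\mathcal S$ is open in the Zariski topology. Each $\cK_c$ is defined by first order formulas, and in each degree a pure algebra is built from finitely many of the $\cK_c$. Induction on the cells thus shows that an ultraproduct of admissible data is admissible. Hence $\mathcal S$ is quasi--compact, which proves (b).

For (c), give $\mathbb K(\pi)$ the Gauss valuation with $|\pi|=\rho^{-1}$. By (a) and (b), the admissible levels form a finite union of sets, each defined by finitely many weak inequalities between continuous piecewise monomial functions. They are bounded by Proposition~\ref{finite}(a).
\end{proof}

\section{Leading Terms}

We now extract an extension of group schemes from a model. Let $\xi$ be a coordinate of $x$ of largest absolute value. Let $\fq\subset\cO$ be a prime containing $\xi$ and $\pi/\xi$, and put $\cV=\cO/\fq$. For the maximal ideal the hypothesis says $|\pi|<|x|<1$. All the constructions below are compatible with passage from $\cV$ to its residue field and to its fraction field.

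Let $\bar H=H\otimes\cV$ and $\bE=\Spec\bar H$, and let $D$ be the dual Hopf algebra. It is commutative, and $d^p=0$ for every $d$ in its augmentation ideal. Let $\phi_0\in L$ be the multiple of the coordinate function corresponding to $\xi$ with $\phi_0(a_1)=1$. Its values on $E$ and on the $a_j$ with $j\ge2$ lie in $\fq$, so $\phi_0^p=0$ in $\bar H$. On the other hand the $p$--th power carries $\{\phi\in L:\phi(a_1)=0\}$ onto a direct summand of $L$. Thus there is an exact sequence
$$1\to\bE_1\to\bE\xrightarrow{\phi_0}\alpha_p\to1,$$
and Frobenius maps $\bE$ onto $\bE_1^{(p)}$. In particular, over a field $\bE$ is the product of an \'etale group and a single $\alpha_{p^h}$. Let $D_1\subset D$ correspond to $\bE_1$.

Define $z\in D$ on products of elements of $L$ by the finite sum
$$z(\phi_1\cdots\phi_n)=\sum_{p^{-j_1}+\dots+p^{-j_n}=1/p}\phi_1(a_{j_1})\cdots\phi_n(a_{j_n}).$$
This is well defined: if $p$ of the factors coincide, then by cyclic symmetry only the terms in which their indices agree survive. The functional $z$ vanishes when $2\le n<p$, and $z(\phi_0h)=h(0)$ for $h\in\bar H$. Hence its reduced coproduct $\bar\Delta z$ lies in $D_1\otimes D_1$, and $D=D_1[z]/(z^p)$.

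For $\gamma$ in the value group, let $\cF_\gamma\subset C^*(\bE)$ be the image of the cochains with $\|\mu\|\le1$ and $|\mu|\le\gamma$. Consider the graded commutative algebras
$$\cK^\flat=\cV\oplus\bigoplus_{c\ge1}\cF_{|\pi|^c}[2c],\qquad \cK^\sharp=\cV\oplus\bigoplus_{c\ge1}\cF_{|x|^c}.$$
Shifting weight $c$ by $[2c]$ is a symmetric monoidal operation on graded complexes. After this shift, $\mu\mapsto\pi^c\mu$ defines a map $\cK\to\cK^\flat$, and the cells of pure algebras and pure modules have degrees $1$ and $0$. We use the word pure in this sense over $\cK^\flat$ and $\cK^\sharp$.

\begin{lemma}
There is a natural map of graded commutative algebras $\cK^\sharp\to\cK^\flat$ which is bijective on $H^j$ for $j\le3$.
\end{lemma}

\begin{proof}
By \eqref{norms}, a monomial of degree $d$ in cohomology which does not involve $s_1$ has norm at most $\sigma^{(d+1)/2p}$. Hence $\bigoplus_c\cF_{\sigma^{-c}}[2c]$ has no cohomology in negative degrees, and its $H^0$ is $\cV[s]$, where $s$ is the Bockstein of $\phi_0$. Truncation gives a map of commutative algebras from $\cV[s]$ to it. Tensor weightwise with $\cK^\sharp$ and multiply. The resulting map is multiplication by $s^c$ in weight $c$.

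This map matches the monomials divisible by $s_1^c$. Since $(2t+4)/2p\le t$ for $t\ge1$, any other monomial of degree at most $2c+3$ has norm at most $\sigma^c$. It therefore does not contribute to $\cF_{|\pi|^c}$.
\end{proof}

Attaching maps and mapping spaces of pure objects involve only cohomology of degree at most $2$. So base change along this map is a symmetric monoidal equivalence on pure algebras, and an equivalence on their pure modules. A pure $\cK$--algebra $\cA$ thus determines a pure $\cK^\sharp$--algebra $\cA^\sharp$, its \emph{leading term}, and similarly for modules and maps. By Lemma~\ref{levels}(a), anything induced from a strictly higher level has \emph{constant} leading term, meaning one extended from its fibre.

\begin{proposition}\label{rigid}
Let $\cA$ and $\cB$ be tensor products of models at a level $\rho>1$. Then every map $\cA_\infty\to\cB_\infty$ of $\cK_\infty$--algebras has a contractible space of filtered lifts. Consequently the model is unique, commutative, and acted on by $E'$.
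\end{proposition}

\begin{proof}
We lift over the cells in order of weight. Suppose that the obstruction in weight $w$ is nonzero, and represent it by a tuple $o$ of classes in $H^{2w+1}(E;\cO)$. By Lemma~\ref{levels}(b) we may lower the level until $\|o\|$ is exactly the $w$--th power of the level, and then continue. This happens only finitely often, since the obstruction groups vanish for $w\ge N$.

Suppose that it happens at all, and take leading terms over the residue field at the final level. Both algebras are constant, and so is the map below the last weight $w$ that was obstructed. Compose with the augmentation of the target. We obtain a map $\Lambda^{\otimes n}\to\cK^\sharp\to C^*(\bE)$ which is trivial in weights less than $w$, and is given in weight $w$ by the nonzero tuple in $H^1(\bE)$ determined by $o$. Its bar construction is dual to a nontrivial algebra map from $D$ to the completion of $P^{\otimes n}$. This is impossible, as the augmentation ideal of $D$ is nilpotent and a power series ring is reduced.

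Thus $\cA\mapsto\cA_\infty$ is fully faithful on tensor products of models, and the remaining assertions follow.
\end{proof}

Let $\cA$ be a model and put $B=\cA^\sharp\otimes_{\cK^\sharp}C^*(\bE)$. Since $\bE$ is unipotent, the bar construction of $C^*(\bE)$ is $\bar H$. The cells of $B$ have degree one, so $\cV\otimes_B\cV$ is concentrated in degree zero and is free over $\bar H$ on a basis of $P^*$. It is a commutative Hopf algebra, and we obtain an extension of affine group schemes
\begin{equation}\label{extension}
1\to\bG\to\widetilde\bG\to\bE\to1,\qquad \bG=\Spec H^*(\Omega X;\cV).
\end{equation}
The natural map $B\to C^*(\widetilde\bG)$ is an equivalence, because on the underlying complexes of $\bE$--modules it is $\Lambda\to C^*(\bG)$. A pure $\cA$--module gives a representation of $\widetilde\bG$ on its fibre, compatibly with maps, tensor products and duals. Replacing $\pi$ by $\pi/t$, for a unit $t$, leaves \eqref{extension} unchanged and multiplies $z$ by $t^{1/p}$.

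\begin{remark}\label{rees}
When $\cV$ is a field, the same construction applies to the Rees algebra $\bigoplus_\gamma\cF_\gamma$ in place of $C^*(\bE)$, with weight $c$ placed in degree $|x|^c$. It makes \eqref{extension} an extension of filtered group schemes, in which $P_w^*$ has filtration $|x|^w$. A matrix coefficient of a pure module which shifts weight by $c$ has filtration $|x|^c$. If $\bG$ acts trivially, this coefficient lies in $\cF_{|x|^c}\cap\bar H$. It is then nilpotent for $c\ge1$, since it vanishes at the reductions of the points of $E$. It is zero for $c>rN$, since $\sigma\le|x|^{-N}$.
\end{remark}

Call a local system of $\F_p$--complexes on $M$ \emph{even} if its homology is finite dimensional, concentrated in even degrees, and acted on trivially by $\pi_1M$. Such local systems correspond to $C^*(M)$--modules with finitely many cells, all of even degree.

\begin{lemma}\label{local}
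Given a model with $|\pi|<|x|<1$ and finitely many even local systems, there is a level $\rho'\le\rho$ at which they all underlie pure modules and the following holds. If $\rho'<\rho$, then over the residue field $\widetilde\bG=\bG\times\bE$, and $\bE$ acts nontrivially on one of the fibres.
\end{lemma}

\begin{proof}
We filter the attaching map of the cells of weight $w$ on the successive quotients spanned by the cells of weights $w-c,\dots,w-1$, for $c=1,2,\dots$. By Lemma~\ref{words}, each obstruction is a matrix over $H^{2c+1}(\cK_\infty/\cK_c)$. Lower the level as in Proposition~\ref{rigid} whenever it is nonzero. After the last such change, all earlier data have constant leading terms, and the last obstruction becomes a nonzero extension class in $H^1(\bE)$.
\end{proof}

\section{An Equation in the Hopf Ring for $BP$}

This section is purely algebraic. We solve the equation that will govern the action of $\bE$ on $\bG$, and bound the number of parameters in its solutions.

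Consider the Hopf ring $H_*(\underline{BP}_{2*};\F_p)$, with products $*$ and $\circ$. In this section homological degrees are halved. Put
$$R=BP_*/p,\quad I=(v_1,v_2,\dots),\quad I_j=(v_1,\dots,v_{j-1}),\quad c_j=1+p+\dots+p^{j-1}.$$
Let $\fr$ be the space of primitives, and $Q$ the space of $*$--indecomposables, with $R$ in degree zero. Both are $R$--algebras under $\circ$, which we write as juxtaposition. Let $F:\fr\to\fr$ be the $p$--th power for $*$. We use the following results of Ravenel and Wilson \cite[\S\S3--5]{RW}.

\begin{itemize}
\item The homology of the identity component of each $\underline{BP}_{2n}$ is polynomial on even classes. Hence $0\to\fr\xrightarrow{F}\fr\to Q$ is exact.
\item $Q$ is generated over $R$ by classes $b_i$ of degree $p^i$, for $i\ge0$ (the $b_{(i)}$ of \cite{RW}). They satisfy $[p](\sum b_it^{p^i})=0$, where $[p]$ is the $p$--series of $BP$. Multiplication by $b=b_0$ is an isomorphism $Q\to\fr$.
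\item For the $I$--adic filtration, $\gr Q$ is the quotient of $R[b_0,b_1,\dots]$ by the regular sequence $\sum_{i=1}^nv_ib_{n-i}^{p^i}$, $n\ge1$. It has a basis of allowable monomials. These include all monomials of degree at most $pc_j$ in the $b_i$ and $v_j,v_{j+1},\dots$, except the multiples of $v_jb^{pc_j}$.
\end{itemize}

Let $\fr_j=Qb^{c_j}\subset\fr$. It vanishes in degrees less than $c_j$, and equals $Rb^{c_j}$ in degree $c_j$.

\begin{lemma}\label{hopf}
\begin{enumerate}
\item[(a)] $I_j\fr_j=0$, and multiplication by $b^{c_j}$ is injective from $(R/I_j)[b_0,b_1,\dots]$ to $\fr$ in degrees at most $(p-1)c_j$.
\item[(b)] $F(b^{c_j})$ is a nonzero multiple of $v_jb^{pc_j}$.
\item[(c)] If $y\in\fr$ has degree at most $c_j$ and $Fy\in I^{n+1}\fr+\fr_j$, then $y\in I^n\fr+\fr_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $I_jb^{c_j-1}=0$ in $Q$. Multiply the $p$--series relation by $b^{c_j-1}$; the coefficient of $t^{p^j}$ gives $v_jb^{c_{j+1}-1}=0$. This proves the first part of (a) by induction, and the second follows from the basis. The primitive $v_jb^{pc_j}$ is therefore nonzero and maps to zero in $Q$. So it is $F$ of a bottom class of $\underline{BP}_{2c_j}$, which proves (b).

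The Hopf ring identity $F(y\circ Vy')=Fy\circ y'$, where $V$ is the Verschiebung, now shows that $F$ raises the $I$--adic order by one. Under $\fr\cong Q$, the map $\gr F$ is the shift $b_i\mapsto b_{i+1}$ followed by multiplication by a unit times $v_1b^{p-1}$. The shift is an isomorphism $\gr Q\to\gr Q/b$. The annihilator of $v_1b^{p-1}$ is $(b)$, since $v_1b^p$ is a member of the regular sequence. So $\gr F$ is injective.

In (c), if $y\notin I^n\fr$, then the leading form of $Fy$ is the leading form of an element of $\fr_j$, and it maps to zero in $\gr Q$. By the basis it is an $R$--multiple of $v_jb^{pc_j}$. Hence subtracting an element of $Rb^{c_j}$ increases the order of $y$, and we repeat.
\end{proof}

Let $K$ be an algebraically closed field of characteristic $p$. We extend $F$ semilinearly to $\fr\otimes K$ and entrywise to matrices. A superscript $(p)$ denotes Frobenius on coefficients from $K$.

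\begin{proposition}\label{equation}
Let $\Theta$ be a square matrix over $\fr\otimes K$ with $F\Theta+\Theta^p=0$.
\begin{enumerate}
\item[(a)] If $\Theta\equiv0$ modulo $I$, then $\Theta=0$.
\item[(b)] Suppose that modulo $I$ the entries of $\Theta$ are polynomials in $b$. Then $\Theta=\sum_jC_jb^{c_j}$, with $C_j$ a matrix over $R/I_j\otimes K$. Modulo $I_j$ we have $C_j^p=\epsilon_jv_jC_j^{(p)}$ for some $\epsilon_j\in\F_p^\times$, and $[C_j^p,C_i]=0$ for $i<j$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\Theta$ lies in $I^n\fr$ with $n\ge1$, then $F\Theta$ lies in $I^{n+2}\fr$. By Lemma~\ref{hopf}(c) with $j$ large, $\Theta$ lies in $I^{n+1}\fr$. This proves (a).

The solutions in any finite dimensional space of matrices form a closed cone, so by (a) reduction modulo $I$ has finite fibres on it. The spectrum of the even part of the dual Steenrod algebra is a connected group. It acts on the Hopf ring by automorphisms fixing $R$ and $b$, and each orbit spans a finite dimensional space. In the situation of (b) it fixes $\Theta$ modulo $I$, hence it fixes $\Theta$. Its invariants in $(R/I_j)[b_0,b_1,\dots]$ are the polynomials in $b$, as it acts transitively on the sequences with a given $b_0\ne0$. By Lemma~\ref{hopf}(a), the component $\Theta_c$ of degree $c$ therefore satisfies
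\begin{equation}\label{invariant}
\Theta_c\in Rb^c+I_j\fr\qquad\text{if } c\le(p-1)c_j.
\end{equation}

Suppose inductively that the part of $\Theta$ in degrees $\ge c_n$ has the asserted form; this is true for large $n$. Let $\Theta_c$ be the highest remaining nonzero component, and let $c_j\le c<c_{j+1}$. Then $F\Theta_c+\Theta_c^p\in\fr_n\subset\fr_{j+1}$. Arguing as in (a), we get $\Theta_c=Cb^c+\eta$, with $C$ a nonzero matrix over $K$ and $\eta\in I\fr$.

Assume that $c>c_j$. Then $b^{(p-1)c}\Theta_c\in\fr_{j+1}$. This follows from \eqref{invariant} if $c\le(p-1)c_j$, and otherwise from $(p-1)c>pc_j$. Also $b^{pc}\in\fr_{j+1}$. Hence $\Theta_c^p$ and $F\Theta_c$ lie in $I^2\fr+\fr_{j+1}$, and Lemma~\ref{hopf}(c) gives $C=0$, a contradiction. So $c=c_j$. Now $F\eta+\eta^p\in\fr_j$, and the argument for (a) gives $\eta\in\fr_j$. Thus $\Theta_c\in Rb^{c_j}$, completing the induction.

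Since $c_{j+1}>pc_j$, for $i\le j$ the number $(p-1)c_j+c_i$ is a sum of $p$ of the $c$'s in only one way. The equation in this degree, together with Lemma~\ref{hopf}(a),(b), gives $C_j^p=\epsilon_jv_jC_j^{(p)}$ for $i=j$, and $(\operatorname{ad}C_j)^{p-1}C_i=0$ for $i<j$.
\end{proof}

\begin{definition}
A \emph{toral system} on a finite dimensional $K$--vector space $T$ is a sequence of finite $\F_p$--subspaces $\fe_1,\dots,\fe_s\subset\operatorname{End}(T)[v]$ with the following properties. The elements of each $\fe_j$ commute and satisfy $e^p=ve$. For $e\in\fe_i$ and $i<j$, the constant term $e(0)$ commutes with $\fe_j$. We put $\fe=\bigoplus_j\fe_j\otimes_{\F_p}K$, and $\bar C=\sum_jC_j(0)$ for $C=(C_j)\in\fe$.
\end{definition}

The operators $\bar C$ commute with one another, and $\bar C^p=0$.

\begin{example}\label{toral}
In Proposition~\ref{equation}(b), set $v=\epsilon_jv_j$ in $C_j$ and set the other $v_i$ equal to zero. Write $C_j=\sum\lambda_ae_a$, with the $e_a$ defined over $\F_p[v]$ and the $\lambda_a\in K$ linearly independent over $\F_p$. Let $\fe_j$ be the $\F_p$--span of the $e_a$. We have $C_j^{p^n}=v^{c_n}C_j^{(p^n)}$, and the $C_j^{(p^n)}$ with $n\ge1$ span $\fe_j\otimes K$, by Moore's determinant. So $\fe_j$ is commutative, and it commutes with $C_i(0)$ and its Frobenius conjugates for $i<j$. Finally $\sum\lambda_a^p(e_a^p-ve_a)=0$. Hence the $\fe_j$ form a toral system, defined over $\F_p$.
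\end{example}

\begin{lemma}\label{summand}
Let $K'\supset K$ be a field, and let $J\ne0$ be a direct summand of $T\otimes K'$ as a module for the operators $\bar C$. Then $\{C\in\fe:\bar CJ=0\}$ has codimension less than $\dim J$.
\end{lemma}

\begin{proof}
We may assume that $K'$ is algebraically closed. Choose $u\in J$ for which the image $\fe u$ of $\fe\otimes K'$ has maximal dimension, and let $\mathfrak s\subset\fe\otimes K'$ be its annihilator. For $C\in\mathfrak s$, maximality gives $\bar CJ\subset\fe u$, and so $\bar C^2J=0$. Let $C_j$ be the last nonzero component of $C$. Then $(\bar C-C_j(0)+C_j)^p=vC_j^{(p)}$. The coefficient of $v$ in this equation has the form
$$C_j^{(p)}(0)=\sum_{a=0}^{p-1}\bar C^a\,\theta\,\bar C^{p-1-a}.$$
Applying this to $u$ and projecting to $J$ shows that $C_j^{(p)}\in\mathfrak s$. By counting dimensions, $\mathfrak s$ is the sum of its intersections with the $\fe_j\otimes K'$, and these are stable under Frobenius. So $\mathfrak s$ is defined over $\F_p$. There are only finitely many such subspaces, so one of them occurs for a dense set of $u$, and it annihilates $J$. Its codimension is $\dim\fe u$, which is less than $\dim J$ by nilpotence.
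\end{proof}

\begin{proposition}\label{rank}
Every irreducible closed subvariety $Z\subset\fe$ contains a point $C$ with $\rk\bar C\ge\dim Z$.
\end{proposition}

\begin{proof}
We use induction on $s$. Let $m$ be the largest rank on $Z$. After shrinking $\fe_s$, we can choose $C\in Z$ with $\chi(C_s)\ne0$ for every nonzero $\F_p$--linear form $\chi$ on $\fe_s$. Over $K(v^{1/(p-1)})$, the space $T$ splits into eigenspaces $T_\chi$, on which $e\in\fe_s$ acts by $\chi(e)v^{1/(p-1)}$. The Galois group multiplies the $\chi$ by elements of $\F_p^\times$. So $T'=\bigoplus_{\chi\ne0}T_\chi$ has dimension $(p-1)n$ for some integer $n$.

Let $\fe'\subset\fe$ consist of the $C'$ with $C'_s=0$ and $\bar C'T'=0$. Each Galois orbit of nonzero $\chi$ imposes one condition on $C_s'$. By Lemma~\ref{summand}, applied to $\fe_1,\dots,\fe_{s-1}$, it imposes at most $\dim T_\chi-1$ further conditions. Hence $\fe'$ has codimension at most $n$, and $Z\cap(C+\fe')$ has dimension at least $\dim Z-n$.

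Let $Y\subset T$ be spanned by the images of the coefficients of the elements of $\fe_s$. It is annihilated by $\fe'$. So the image of every operator from $Z\cap(C+\fe')$ contains $\bar CY$, and its rank modulo $\bar CY$ is at most $m-\dim\bar CY$. The same bound holds on the cone at infinity of this variety, which lies in $\fe'$. By induction that cone contains a point whose image $J$ has dimension at least $\dim Z-n$. Thus
$$m\ge\dim(J+\bar CY)\ge\dim Z-n+\rk\bigl(\bar C\mid(Y+J)/J\bigr).$$

The space $J$ is annihilated by $\fe_s$. So on $(Y+J)/J$ the operator $\bar C-C_s(0)+C_s$ has exactly $(p-1)n$ nonzero eigenvalues, and their product is a nonzero constant times $v^n$. This product is a sum of minors of size $(p-1)n$. If the rank at $v=0$ is $m'$, each such minor is divisible by $v^{(p-1)n-m'}$. Hence $m'\ge(p-2)n\ge n$.
\end{proof}

\section{The Action on Loop Space Homology}

We return to the extension \eqref{extension}, over the residue field $K$ of an admissible datum with $|\pi|<|x|<1$. As $\bG$ is commutative, $\bE$ acts on it by conjugation. It therefore acts on the completion $\widehat P=K[[u_1,\dots,u_k]]$.

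\begin{proposition}\label{action}
This action factors through $\phi_0:\bE\to\alpha_p$. Let $\delta$ be the derivation by which $z$ acts, and let $\ell\in\operatorname{End}(U)$ be its linear part. If $\ell=0$ then $\delta=0$. The matrix $\ell$ commutes with $E'$, and the coefficients of $\delta$ generate a field of transcendence degree at most $\rk(\ell\mid U^{E'})$ over $\F_p$.
\end{proposition}

\begin{proof}
We let $\Omega X$ vary over $M$ as the fibre of $LX/E\to M$, where $LX$ is the free loop space. The fibrewise cochains underlie the module $\cA\otimes_{\cA\otimes_\cK\cA}\cA$, whose skeleta are pure. So the associated representation is conjugation on $\bG$. The restriction of this fibration to $X$ is $p$--locally trivial, because $X$ is $p$--locally an $H$--space.

\smallskip\noindent\emph{Step 1: auxiliary spaces.}
Let $h$ be $BP$ or $BP\wedge BP$. For $u\in\widetilde h_{2n}(\Omega X)$, let $Z(u)$ be the corresponding component of $\Omega^{\infty+2n}(h\wedge\Omega X)$. The monomials in the $u_i$ split $\Sigma^\infty\Omega X$ into even spheres. So $Z(u)$ is a product of components of spaces $\underline{BP}_{2c}$, and has even homology of finite type. The group $E$ acts trivially on the torsion--free group $h_*(\Omega X)$. Hence $Z(u)$ is the fibre of a fibration over $M$, and its truncated chains form an even local system.

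Apply Lemma~\ref{local} to the chains of $\Omega X$ and of the spaces $Z(gu_i)$, $g\in E'$, truncated in a large degree. At the resulting level $\rho'$, the group $\bG$ acts trivially, since the local systems are trivial over $X$. So $\bE$ acts on these homology groups. The action commutes with the maps induced by fibrewise maps between products of our spaces and of constant spaces with even homology. By Remark~\ref{rees} it raises degrees by at most $2rN$, so the truncation will play no role, and the \'etale factor of $\bE$ acts trivially. The faithful quotient is therefore some $\alpha_{p^e}$. If $e=0$, then $\rho'=\rho$ and $\delta=0$, and we are done. Otherwise let $\partial$ generate its Lie algebra. Then $\partial^p=0$.

\smallskip\noindent\emph{Step 2: the equation.}
Take $h=BP$. Since $\partial$ is a coderivation, $\partial[u_i]=[u_i]*\Theta(u_i)$ for a primitive class $\Theta(u_i)$. Such a class is a polynomial in $u_1,\dots,u_k$ without constant term and with coefficients in $\fr\otimes K$. Extend $\Theta$ to a derivation of these polynomials.

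Evaluating polynomials with coefficients in the spaces $\underline h_{2c}$ gives fibrewise maps from a constant space times $\prod_iZ(u_i)$ to each of our spaces $Z(u)$. In our range of degrees they are surjective on homology even when the second variable is fixed. It follows that $\partial$ is determined by $\Theta$, that it is a derivation for $*$, and that it acts on primitives by $\Theta$. In particular $\Theta\ne0$. For a derivation $\partial$ and an element $y$ of a commutative $\F_p$--algebra we have the operator identity
\begin{equation}\label{jacobson}
(\partial+y)^p=\partial^p+y^p+\partial^{p-1}(y).
\end{equation}
So $\partial^p[u_i]=0$ says that
$$F\Theta(u_i)+\Theta^p(u_i)=0\qquad(1\le i\le k).$$

The linear part $\Theta_1$ of $\Theta$ is thus a $k\times k$ matrix satisfying the equation of Proposition~\ref{equation}. A solution of the displayed system with $\Theta_1=0$ is zero, since $F$ annihilates its terms of lowest order in the $u_i$. Hence a solution with $\Theta_1\equiv0$ modulo $I$ is zero. In bounded degrees these are homogeneous equations over $\F_p$ in finitely many unknowns. So all coefficients of $\Theta$ are algebraic over those of $\Theta_1$ modulo $I$.

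\smallskip\noindent\emph{Step 3: the generators are spherical.}
For a monomial $u$, let $\iota_u\in H^*(Z(u_i))$ be the Thom class of the corresponding factor. The evaluation map from $\Sigma^{\infty+2m_i}Z(u_i)_+$ to $H\F_p\wedge\Omega X$ induces an equivariant map
$$H_*(Z(u_i))\to P,\qquad y\mapsto\sum_u\langle\iota_u,y\rangle u,$$
which sends $[u_i]$ to $u_i$.

The two units $BP\to BP\wedge BP$ induce equivariant maps on $H_*(Z(u_i))$. They agree on $[u_i]$, because $u_i$ is spherical, and so they agree on the $\bE$--submodule which it generates. Let $\vartheta$ be a Steenrod operation of positive degree. Applying $\vartheta$ to the first factor of $BP\wedge BP$ gives a cohomology class whose two pullbacks are $\vartheta\iota_u$ and $0$. Therefore $\vartheta\iota_u$ vanishes on this submodule.

Stabilization to $H_*(BP)\subset H_*(H\F_p)$ kills $I$, sends $b$ to $1$, and sends the other $b_i$ to polynomial generators. So modulo $I$ the entries of $\Theta_1$ are multiples of powers of $b$, and Proposition~\ref{equation}(b) applies. The linear part of the action of $\partial$ on $P$ is then $\sum_jC_j(0)$. This matrix has the same coefficients as $\Theta_1$ modulo $I$, so it is nonzero.

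\smallskip\noindent\emph{Step 4: conclusion.}
We have shown that $\alpha_{p^e}$ acts faithfully on $\widehat P$. At a level below $\rho$ the conjugation action is trivial, so $\rho'=\rho$. If $\iota_u$ has degree $2c>0$, then $\iota_u^p=\mathcal P^c\iota_u$. By Step 3 the corresponding matrix coefficients have $p$--th power zero. Hence $e=1$, and we may take $\partial=z$. Then $\ell=\bar C\ne0$, where $C$ is the point of the toral system of Example~\ref{toral}.

An element $g\in E'$ takes $u_i$ to a spherical class. So it acts on the indecomposables of $BP_*(\Omega X)$ by its integer matrix. By Proposition~\ref{rigid} the maps $Z(u_i)\to Z(gu_i)$ commute with $\partial$. Hence $E'$ commutes with $\Theta_1$, and with each $\fe_j$. A nonzero element of $\fe_j$ has a nonzero eigenvalue, and its eigenspace contains a nonzero vector fixed by the $p$--group $E'$. So the toral system restricts faithfully to $U^{E'}$. Apply Proposition~\ref{rank} on $U^{E'}$ to the Zariski closure of $C$ over $\overline\F_p$. It shows that the coordinates of $C$ have transcendence degree at most $\rk(\ell\mid U^{E'})$. By Steps 2 and 3, the coefficients of $\delta$ are algebraic over them.
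\end{proof}

\section{Bounding the Rank}

In this section we identify the remaining obstruction to splitting \eqref{extension}, and prove the main theorems. We work at first over $\cV=\cO/\fq$ as in \S3. Let $\widetilde P\supset\widehat P$ be the complete Hopf algebra dual to the coordinate ring of $\widetilde\bG$. Let $\fn\subset\widehat P$ be the space of primitives; it has topological basis the $u_i^{p^j}$.

Frobenius annihilates $\bG$, whose coordinate ring is a divided power algebra. It therefore induces a homomorphism $\bE\to\widetilde\bG^{(p)}$. This is trivial on the Frobenius kernel of $\bE$, because $\widehat P$ is reduced. As $\cV$ is perfect, we obtain a canonical splitting of \eqref{extension} over $\bE_1$. By Proposition~\ref{action}, applied over the fraction field, $\bE_1$ centralizes $\bG$. So $\widetilde P$ contains the commutative Hopf algebra $\widetilde P_1=\widehat P\otimes D_1$. Let $\pr:\widetilde P_1\to\widehat P$ be the projection.

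\begin{definition}
A \emph{good lift} is a lift $\tilde z\in\widetilde P$ of $z$ such that $\bar\Delta\tilde z=\bar\Delta z$, the power $\tilde z^p$ lies in $\widetilde P_1$, and $f=\pr(\tilde z^p)$ lies in $U$.
\end{definition}

\begin{lemma}\label{lifts}
\begin{enumerate}
\item[(a)] Good lifts exist, and every good lift over the fraction field of $\cV$ is defined over $\cV$.
\item[(b)] If $\cV$ is a field, then for any good lift the coefficients of $\ell$ and $f$ generate a field of transcendence degree at most $\dim U^{E'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coordinate ring of $\widetilde\bG$ is free over $\bar H$. So the splitting over $D_1$ extends to a section $D\to\widetilde P$ of $D$--comodules. Let $\tilde z$ be the image of $z$. Then $\psi=\bar\Delta\tilde z-\bar\Delta z$ is coinvariant in each variable, and hence is a symmetric $2$--cocycle in $\widehat P\,\widehat\otimes\,\widehat P$. The derivation $\partial=[\tilde z,-]$ of $\widetilde P_1$ commutes with the coaction. So it acts on $\widehat P$ by $\delta$, and on $D_1$ by cap product with an additive function on $\bE_1$ with coefficients in the augmentation ideal of $\widehat P$.

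By \eqref{jacobson},
$$\bar\Delta(\tilde z^p)=\psi^p+\partial^{p-1}(\psi+\bar\Delta z).$$
In particular $\tilde z^p\in\widetilde P_1$. The projection of $\partial^{p-1}\bar\Delta z$ is obtained by evaluating $z$ on products of between $2$ and $p-1$ additive functions, so it is zero. Thus $W=\pr(\tilde z^p)$ satisfies $\bar\Delta W=\psi^p+\delta^{p-1}\psi$.

Modulo coboundaries, the symmetric $2$--cocycles have as a basis the Witt cocycles of the elements $u_i^{p^j}$ \cite[II, \S3]{DG}. The $p$--th power is injective on this quotient. The derivation $\delta$ annihilates it, since $\delta$ takes the Witt cocycle of $y$ to $\bar\Delta(y^{p-1}\delta y)$. So $\psi$ is a coboundary. After changing $\tilde z$ by an element of $\widehat P$, we may assume that $\psi=0$ and $W\in\fn$.

The remaining freedom is to add an element $y\in\fn$ to $\tilde z$, which adds $y^p+\delta^{p-1}y$ to $W$. Here $\delta y$ depends only on the linear part $y_0$ of $y$. The vanishing of the coefficients of $u_1^p,\dots,u_k^p$ is a system of $k$ equations, expressing the $p$--th powers of the coordinates of $y_0$ as affine linear functions of $y_0$. It defines a finite free $\cV$--algebra. So it has solutions, and all of them lie in $\cV$. The other coefficients of $y$ are then determined by taking $p$--th roots. This proves (a).

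Projecting the equation $\partial(\tilde z^p)=0$ to $\widehat P$ and taking linear terms gives $\ell f=0$. For $g\in E'$, the element $g\tilde z=\tilde z+y$ is another good lift. By the system just described, $y_0$ is algebraic over the coefficients of $\delta$. The same is then true of $gf-f=\ell^{p-1}y_0$. So $f$ lies in an affine space with direction $U^{E'}\cap\ker\ell$, defined over the algebraic closure of the field of coefficients of $\delta$. Now (b) follows from Proposition~\ref{action}.
\end{proof}

\begin{proposition}\label{improve}
Suppose that $\cV=K$ is the residue field, that $\ell=0$, and that $f=0$ for some good lift. Then some higher level is admissible.
\end{proposition}

\begin{proof}
Since $\delta=0$, the extension is central. Its commutator is bimultiplicative, and so defines an algebra map $D\to\widehat P\otimes\bar H$. The augmentation ideal of $D$ maps to elements with $p$--th power zero, and these are divisible by $\phi_0$. Hence $\bE_1$ is central, and $\widetilde P$ is commutative. Now $\tilde z^p$ is primitive and lies in $\widehat P$, so $\tilde z^p=f=0$. We obtain a splitting of Hopf algebras $\iota:D\to\widetilde P$.

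We check that $\iota$ respects the filtrations of Remark~\ref{rees}, which we view dually as norms. Choose a section $\gamma:D\to\widetilde P$ of comodules, with $\gamma(1)=1$, which does not increase norms. It is the convolution of a map $\varphi:D\to\widehat P$ with $\iota$, and $\gamma(d)^p=\varphi(d)^p$. The norm on $P$ is multiplicative, so $\varphi$ does not increase norms. Neither does its convolution inverse, and hence neither does $\iota$.

Thus the leading term becomes constant over the Rees algebra, by an equivalence which is the identity on restriction to the trivial group. In integer weights, the Rees algebra differs from $\cK^\sharp$ only in weights $\le0$. Relative to restriction to the trivial group, the difference lies in degrees $\ge1$. After tensoring with $\cA^\sharp$, the difference in positive weights therefore lies in degrees $\ge2$. The cells of $\Lambda$ have degree one, so the map from $\Lambda$ lifts to $\cA^\sharp$. Hence $\cA^\sharp$ is constant.

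Up to the shift in degrees, $\cK^<$ is the homotopy pullback of $\cK\to\cK^\flat\leftarrow K$. We have pure algebras $\cA$ and $\Lambda$ over the two ends, and an equivalence between them over $\cK^\flat$. Gluing their attaching maps cell by cell produces a pure $\cK^<$--algebra which induces $\cA$. By Lemma~\ref{levels}(a), its $w_0$--skeleton is defined at some higher level. That level is admissible by Proposition~\ref{finite}(c).
\end{proof}

We are now in a position to prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{sharp}]
We first choose a valuation. Let $\nu_1,\dots,\nu_n$ be the divisorial valuations given by the components of $\pi=0$ in the rings $B_i$ of Proposition~\ref{compact}. There is at least one, by Proposition~\ref{finite}(b). Each has a residue field of transcendence degree $r=\rk E$. For each $j$ choose $r+1$ polynomials in $\F_p[x,\pi]$ of equal value under $\nu_j$, whose ratios have residues generating a field of transcendence degree $r$. Let $\mathfrak a$ be the product of the $n$ ideals they generate.

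Choose $\nu=\nu_j$ minimizing $\nu(\mathfrak a)/\nu(\pi)$, and write this minimum as a fraction $d/e$. For $g\in\mathfrak a$, the element $g^e/\pi^d$ lies in every $B_i$, by normality. So it lies in every ring in $\mathcal S$. By construction, the residues of these elements at $\nu$ generate a field of transcendence degree $r$.

Extend $\nu$ to an admissible datum $(\cO,x,\pi)$, with maximal ideal $\fm$ and residue field $K$. Then $|x|<1$, by Proposition~\ref{finite}(a). If $|\pi|\le|x|^2$, choose a good lift and let $K_0\subset K$ be generated by the coefficients of $\ell$ and $f$. Otherwise let $K_0=\F_p$.

Suppose that $r>\dim U^{E'}$. By Lemma~\ref{lifts}(b), the residue of some $g^e/\pi^d$ is transcendental over $K_0$. Choose a valuation ring $\cV$ of $K$ which contains $K_0$ but not this residue, and let $\cO'\subset\cO$ be its inverse image. Then $(\cO',x,\pi)$ is not admissible. By Proposition~\ref{compact}(c) there is an admissible datum $(\cO',x,\pi')$ of largest level. The ratio $t=\pi/\pi'$ lies in the maximal ideal of $\cO'$. By Proposition~\ref{finite}(b) we have $|\pi'|\le|x|^2$ for $\cO'$, and hence $|\pi|\le|\pi'|\le|x|^2$ for $\cO$.

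Form the extension \eqref{extension} for $(\cO',x,\pi')$ over $\cV=\cO'/\fm$. By the uniqueness of models, over $K$ it is the extension for $(\cO,x,\pi')$. If $t\in\fm$, this extension is constant. If $t$ is a unit of $\cO$, it is the extension for $(\cO,x,\pi)$, with $z$ multiplied by $\bar t^{1/p}$. In either case it has a good lift with invariants
$$\ell'=\bar t^{1/p}\ell,\qquad f'=\bar tf.$$
By Lemma~\ref{lifts}(a) this lift is defined over $\cV$. As $K_0\subset\cV$, both $\ell'$ and $f'$ vanish in the residue field of $\cV$. Proposition~\ref{improve} now contradicts the maximality of the level. Hence $\rk E\le\dim U^{E'}$.

For the second inequality we recall a standard estimate (compare \cite{AB}). Let $\Gamma$ be an elementary abelian $p$--group acting faithfully on a lattice $A$. Filter $A$ by saturated sublattices with rationally irreducible quotients. At least $\rk\Gamma$ of the quotients are nontrivial. Each of these has rank $p-1$, and its reduction modulo $p$ has one dimensional invariants. So
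\begin{equation}\label{lattice}
\dim(A/pA)^\Gamma\le\rk A-(p-2)\rk\Gamma.
\end{equation}
The group $E'$ acts faithfully on the lattice of primitives, since a unipotent automorphism of finite order of $H_*(X;\Z)$ is trivial. Hence $\rk E\le k-(p-2)\rk E'$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
It remains to allow circles. Let $G=(\Z/p)^r$, and suppose that $a$ of the $n_i$ equal $1$. Then $\pi_1(X/G)$ is an extension of $G$ by $A=\Z^a$. It acts freely on the universal cover of $X$, which has the homotopy type of a product of $k-a$ simply connected odd spheres.

Let $G_0$ be the kernel of the action of $G$ on $A$. Its inverse image in $\pi_1(X/G)$ is a central extension of a finite abelian group by a torsion--free group, so it is abelian. Taking $p$--th powers defines a homomorphism $G_0\to(A/pA)^G$, whose kernel is isomorphic to the torsion subgroup of this inverse image. By \eqref{lattice} the kernel has rank at least
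$$r-\rk(G/G_0)-\dim(A/pA)^G\ge r-a.$$
It acts freely on the universal cover, so $r-a\le k-a$ by Theorem~\ref{sharp}. (If $k=a$, the cover is contractible and finite dimensional, so the torsion subgroup is trivial.)
\end{proof}

Corollary~\ref{groups} follows, since the orbit space of a free action on a product of spheres is a closed manifold, and so has the homotopy type of a finite complex.

\begin{example}
Let $G$ be a non--abelian $p$--group of rank $r<p$ whose center is cyclic and which has an abelian subgroup of index $p$. By \cite{ADU}, $G$ acts freely and smoothly on $\mathbb S^{2p-1}\times\mathbb S^{2p-3}\times\dots\times\mathbb S^{2(p-r)+1}$. By Theorem~\ref{main} it acts freely on no product of fewer than $r$ odd spheres, whatever their dimensions.
\end{example}

\begin{remark}
The hypothesis on the dimensions enters through the fact that $H_*(\Omega X)$ is a polynomial algebra concentrated in even degrees. An even dimensional sphere contributes a class of odd degree, and the cell structure of \S2 is then no longer available.
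\end{remark}

\end{document}
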